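\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\sN}{\mathsf N}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\Err}{\mathrm{Err}}

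\begin{document}
\title[Quasilinear Schr\"odinger equations with trapping]{Quasilinear Schr\"odinger equations with normally hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the local Cauchy problem for general quasilinear Schr\"odinger equations on manifolds with Euclidean ends when the non-trapping condition fails and the trapped set of the initial metric is normally hyperbolic. The problem is well-posed, with a finite loss of derivatives, if the first order terms amplify waves along trapped geodesics more slowly than the unstable Jacobian grows. It is ill-posed if they amplify them faster.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the local solvability of
\begin{equation}\label{eq:main}
i\pa_tu+g^{jk}(x,u,du)\nabla_j\nabla_ku=F(x,u,du),\qquad u(0)=u_0,
\end{equation}
when the metric determined by the initial data has trapped geodesics. For general $F$, all existence theorems known to us exclude this situation. We show that normally hyperbolic trapping can be allowed, and we find the threshold for well-posedness. When the trapped set consists of one closed geodesic $\gamma$, the condition is
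\[
\Big|\oint_\gamma Z^\flat\Big|<\log J^u(\gamma),
\]
where $Z$ is the real first order part of the linearized equation and $J^u(\gamma)$ is the unstable Jacobian of the Poincar\'e map. Under the opposite strict inequality the problem is ill-posed.

To describe the setting, let $X$ be a connected manifold of dimension $n\geq2$ which, outside a compact set, consists of finitely many ends, each identified with the exterior of a ball in $\R^n$. Fix a Riemannian metric $e$ which is Euclidean in the ends. It defines $\nabla$, $\dv$, $\Delta_e$ and the spaces $H^{s,r}=\la x\ra^{-r}H^s(X)$. We assume that $g$ is real and positive definite, and that $g$ and $F$ are smooth in the real sense, with all derivatives bounded where $(u,du)$ is bounded. We also assume that $F(x,0,0)=0$, and that $g(x,0,0)-e$ and the differential of $F$ in $(u,du)$ at zero are $\cO(\la x\ra^{-2})$ together with all their $x$-derivatives. No Hamiltonian or gauge structure is required.

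Fix $u_*\in H^{\infty,2}$, of any size, and put $g_*=g(x,u_*,du_*)$. The linearization of \eqref{eq:main} at $u_*$ reads
\[
i\pa_tv+\dv(g_*dv)=Wv+\tilde W\bar v+cv+\tilde c\bar v
\]
with complex vector fields $W,\tilde W$. Let $Z=\re W$ and $z_*=\xi(Z)/|\xi|_{g_*}$, a function on $S^*X$. Our hypothesis on the geodesic flow $\varphi^\tau$ of $g_*$ is:
\begin{itemize}[leftmargin=1cm]
\item[(H)] The set $\Gamma\subset S^*X$ of points with bounded orbit is a compact smooth submanifold. There is a continuous invariant splitting $T_\Gamma S^*X=T\Gamma\oplus E^u\oplus E^s$ such that $d\varphi^{-\tau}|_{E^u}$ and $d\varphi^{\tau}|_{E^s}$ decay exponentially as $\tau\to\infty$, uniformly on $\Gamma$, while $\|d\varphi^\tau|_{T\Gamma}\|\leq C_\ep e^{\ep|\tau|}$ for every $\ep>0$.
\end{itemize}
The rank of $E^u$ is arbitrary. With $J^u_\tau=|\det d\varphi^\tau|_{E^u}|$, set
\[
\Theta=\lim_{\tau\to\infty}\frac1\tau\max_{\rho\in\Gamma}\Big(\int_0^\tau z_*(\varphi^{\tau'}\rho)\,d\tau'-\log J^u_\tau(\rho)\Big).
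\]
The limit exists by subadditivity, and it does not change if a gradient is added to $Z$.

The difficulty in \eqref{eq:main} is that a wave packet of frequency $|\xi|$ travels at speed $2|\xi|$, and its mass is multiplied by $\exp\int z_*$ on the way. Mizohata \cite{Mi} for the flat metric, and Ichinose \cite{Ic} for variable ones, showed that well-posedness of the linear problem in $L^2$ forces these integrals to be bounded. On a closed geodesic this fails for generic $Z$. Accordingly, Kenig, Ponce and Vega \cite{KPV} solved \eqref{eq:main} on $\R^n$ for non-trapping initial metrics. The same hypothesis is made in the low regularity theory of Marzuola, Metcalfe and Tataru \cite{MMT} and in the ultrahyperbolic results \cite{KPRV,PT}. It can be dispensed with when a special structure provides energy estimates, as in \cite{FI}. If $X$ is not contractible, then every metric of the kind considered here has trapped geodesics \cite[\S3.7]{PSU}, so there are no non-trapping data at all.

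In the presence of trapping the local smoothing estimate fails \cite{Doi96}. For hyperbolic orbits it survives with a small loss \cite{Bu,Chr}, and Strichartz estimates may hold with none; see \cite{HSTZ,Zh} for recent results. However, any loss in local smoothing prevents one from treating $Zv$ as a perturbation, even if $Z$ is small. Our results are as follows.

\begin{thm}\label{thm:wp}
Assume \textup{(H)} and $\Theta<0$. There are integers $s_0,\ell$ and constants $\ep,T,C>0$ such that for $\|u_0-u_*\|_{H^{s_0+\ell+2,2}}\leq\ep$ the problem \eqref{eq:main} has a unique solution $u\in L^\infty([-T,T];H^{s_0,2})$. For each even $s\geq s_0$, the norm of $u$ in $L^\infty H^{s,2}$ is bounded in terms of $\|u_0\|_{H^{s+\ell+2,2}}$. Two such solutions satisfy
\begin{equation}\label{eq:lip}
\|u-u'\|_{L^\infty H^{0,2}}\leq C\|u_0-u_0'\|_{H^{\ell,2}}.
\end{equation}
\end{thm}

By interpolation, the solution thus depends continuously on the data in $H^{\infty,2}$.

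\begin{thm}\label{thm:ip}
Assume \textup{(H)} and $\Theta>0$. Then the conclusion of Theorem~\ref{thm:wp} is false. Moreover, let $u\in C^\infty([0,T];H^{\infty,2})$ be any solution with $u(0)=u_*$. For all $v_0$ in a residual subset of $H^{\infty,2}$, the linearization of \eqref{eq:main} along $u$ has no solution with $v(0)=v_0$ in any of the spaces $L^\infty([0,T'];H^{-j})$, $T'>0$, $j\in\mathbb N$.
\end{thm}

If the linear part of \eqref{eq:main} is $i\pa_t+\Delta_g$ for a metric satisfying (H), then at $u_*=0$ the field $Z$ is a gradient. So $\Theta<0$, and small data can be evolved \emph{for every nonlinearity}. An example is $X=\R_r\times S^{n-1}$ with $g=dr^2+(1+r^2)g_{S^{n-1}}$, which for $n=2$ is the catenoid. Here $\Gamma$ is the cosphere bundle of the waist $r=0$, the flow on $\Gamma$ is periodic, and the normal linearization is $\ddot r=r$. For the equation $i\pa_tu+\Delta_gu=|u|^2Z_0u$, with $Z_0$ a real vector field, one finds
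\[
\Theta=\frac1{2\pi}\max_\gamma\oint_\gamma|u_*|^2Z_0^\flat-1,
\]
where $\gamma$ runs over the oriented great circles of the waist. Thus local well-posedness can break down at an explicit size of the data. We do not treat the case $\Theta=0$ or optimize $s_0$ and $\ell$, and we do not know whether (H) can hold with $\Gamma\neq\emptyset$ on $X=\R^n$.

The proofs start from an idea of Hintz and Vasy \cite{HV}. A positive commutator at $\Gamma$ necessarily degenerates there. But one can measure the solution in a norm built from quantized defining functions $\phi_\pm$ of the unstable and stable manifolds, and recover the solution itself from the non-degeneracy of $\{\phi_+,\phi_-\}$. Only the standard calculus is needed, which is what allows us to handle a trapped set that moves with the unknown and has finite regularity. The norm of \cite{HV} is too weak at $\Gamma$ to absorb $Zv$. We replace it by an energy
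\[
\sum_{k=0}^m\delta^k\|AQ^{\otimes k}v\|^2,
\]
where $Q$ quantizes $|\xi|\phi_+$ and $A$ localizes to $|\phi_-|\lesssim\delta$. The bracket then produces exactly the unstable Jacobian, in lower as well as upper bounds.

Commuting $Q$ through the equation and shrinking $\delta$ is due to Dyatlov \cite{Dy}, for stationary problems with $E^u$ of rank one. Hintz \cite{Hi21,Hi26} developed this for wave equations on asymptotically stationary spacetimes. Regularity under products of the $Q$'s goes back to \cite{HMV}. The rate $\frac12\log J^u$ is known as the size of the resonance gap \cite{GS,NZ,Dy}, see also \cite{WZ}, so for linear time-independent equations the condition $\Theta<0$ is the one these works suggest. Losses at trapping were overcome in the global theory of quasilinear wave equations in \cite{HV16}; for \eqref{eq:main}, infinite speed of propagation makes them an obstacle to local existence.

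Section~\ref{sec:lin} contains the linear estimate. Theorem~\ref{thm:wp} is proved in Section~\ref{sec:nl}, and Theorem~\ref{thm:ip} in Section~\ref{sec:ip}.

\section{Energy estimates for time-dependent linear equations}\label{sec:lin}

\subsection{Notation and definitions}

Our reference for the calculus is \cite[\S18.1]{Ho}.

\begin{itemize}[leftmargin=0.8cm]
\item We write $a\in S^{k,r}$ if $|\pa_x^\alpha\pa_\xi^\beta a|\leq C_{\alpha\beta}\la x\ra^r\la\xi\ra^{k-|\beta|}$ in a fixed finite atlas containing the ends. The class $\Psi^{k,r}$ consists of the operators $\Op(a)+R$ with $R\colon H^{-j,r'}\to H^{j,r'-r}$ for all $j,r'$. Here $\Op$ is properly supported, and $[\pa_x,\Op(a)]=\Op(\pa_xa)$ far out in the ends. Symbols may be matrix valued. They may depend on $t$, and then seminorms include $t$-derivatives. Homogeneous symbols are tacitly cut off near $\xi=0$.

\item Each estimate of the calculus involves finitely many seminorms, whose number depends only on $n$ and on the orders concerned. By mollification it holds for symbols with finitely many derivatives, for which we keep the notation above. In this section the number of steps and the range of orders are bounded in terms of an integer $m$, fixed in Lemma~\ref{lem:pert}. We let $N=N(n,m)$ be a number of derivatives of the coefficients which suffices for all steps. An operator is \emph{negligible} if its order is as negative as the argument requires.

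\item We use the sharp G\aa rding inequality as follows. If $c\in S^{2\sigma+1,-1}$ is Hermitian and non-negative, and $\tilde A\in\Psi^{0,0}$ is uniformly elliptic on a uniform neighborhood of $\supp c$, then $\re\la\Op(c)v,v\ra\geq-C\|\tilde Av\|^2_{H^{\sigma,-1/2}}$ up to negligible terms.

\item For a metric $g=g(t)$ we write $|\xi|=|\xi|_g$, $p=|\xi|^2$ and $V=H_{|\xi|}$, so that $H_p=2|\xi|V$. Functions on $S^*X$ are identified with homogeneous functions of degree $0$. Hamilton vector fields of homogeneous functions of degree $1$ act on them.

\item On a time interval of length at most $1$, put $\|v\|_{\cX^\sigma}=\|v\|_{L^\infty H^\sigma}+\|v\|_{L^2H^{\sigma+1/2,-3/4}}$. Interpolation gives
\begin{equation}\label{eq:interp}
\|v\|_{L^2H^{\sigma,-1/2}}\leq C\|v\|_{\cX^{\sigma-1/3}}.
\end{equation}

\item We fix non-increasing $\chi_j\in C^\infty(\R;[0,1])$, $j\geq0$, equal to $1$ on $(-\infty,1]$ and supported in $(-\infty,2)$, with $\chi_{j-1}=1$ near $\supp\chi_j$.

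\item Let $\sC v=\bar v$. We call
\[
L=\pa_t+iP+iB+i\tilde B\sC,\qquad Pv=-\dv(g(t)dv),\qquad 0\leq t\leq T,
\]
\emph{admissible} with constants $\ep_0,M,M'$ if the following holds. First,
\[
\la x\ra^2|\nabla^j(g-g_*)|\leq\ep_0,\qquad\la x\ra^2|\pa_t^i\nabla^jg|\leq M\qquad(1\leq i\leq N,\ j\leq N).
\]
Second, $B,\tilde B\in\Psi^{1,-2}$, and the principal symbol $b$ of $B$ satisfies $\im b=|\xi|(z+V\beta)$ with homogeneous $z,\beta\in S^{0,-2}$ and $|z-z_*|\leq\ep_0$. Third, the seminorms of $B,\tilde B,z,\beta$ up to order $N$ are at most $M'$.

\item A compact invariant manifold with a splitting as in (H) is $r$-normally hyperbolic for every $r$. By Hirsch, Pugh and Shub \cite[Theorem~4.1]{HPS}, near it there are smooth locally invariant manifolds $\Gamma_+$ and $\Gamma_-$, tangent to $T\Gamma\oplus E^u$ and $T\Gamma\oplus E^s$ respectively. Backward orbits in $\Gamma_+$ converge to $\Gamma$. Every vector field which is $C^r$-close to the generator has locally invariant $C^r$ manifolds which are $C^r$-close to $\Gamma_\pm$.
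\end{itemize}

\subsection{Details on the geometric setup}

Given maps $\phi_+,\psi$ from an open subset of $S^*X$ to $\R^D$, we write
\begin{equation}\label{eq:Y}
q_i=|\xi|\phi_{+,i},\qquad Y=\sum_i\psi_iH_{q_i},\qquad\lambda=\sum_iH_{q_i}\psi_i.
\end{equation}
We begin with the metric $g_*$.

\begin{lemma}\label{lem:geom}
Assume \textup{(H)}. On a neighborhood $O$ of $\Gamma$ there are smooth maps $\phi_\pm,\psi$ to $\R^D$ and a smooth real matrix $\sN$ such that, for some $\nu>0$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.9cm]
\item the components of $\phi_\pm$ generate the ideal of functions vanishing on $\Gamma_\pm$, and $|\psi|\leq C|\phi_-|$;
\item $V\phi_+=-\sN\phi_+$, $\sN+\sN^T\geq4\nu$, and $V|\phi_-|^2\geq4\nu|\phi_-|^2$;
\item $\big|(V-Y)|\phi_-|^2\big|\leq C(|\phi_+|+|\phi_-|)|\phi_-|^2$, and on $\Gamma$ one has $\lambda>0$ and $\log J^u_\tau=\int_0^\tau\lambda\circ\varphi^{\tau'}d\tau'+\cO(1)$.
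\end{enumerate}
Moreover, there is a function $f=\chi_O(|\phi_+|^2-|\phi_-|^2)-f_0\in S^{0,0}$ on $S^*X$, with $\chi_O\in C_c^\infty(O)$ and $\pa_xf\in S^{0,-1}$, such that $\chi_O=1$ and $f_0=0$ on a neighborhood $O'$ of $\Gamma$, and $Vf\leq-c\la x\ra^{-3/2}$ outside $O'$.
\end{lemma}

\begin{proof}
View $S^*X$ as $\{|\xi|=1\}$, and let hats denote cones. The symplectic form is invariant, so the rates in (H) make $E^u$ orthogonal to $T\hat\Gamma_+$ and $E^s$ orthogonal to $T\hat\Gamma_-$. Counting dimensions, $E^u$ and $E^s$ are the full symplectic orthocomplements of these spaces. In particular they are smooth.

By averaging over a long time interval, choose smooth inner products for which the flow strictly contracts $E^s$ and
\[
\pa_\tau|d\varphi^\tau w|^2\big|_{\tau=0}=2\la Sw,w\ra,\qquad w\in E^u,
\]
with $S$ symmetric and positive definite. Identify a neighborhood of $\Gamma$ with a neighborhood of the zero section in the normal bundle of $\Gamma_+$. Give this bundle a metric which over $\Gamma$ is that of $E^s$, embed it isometrically in a trivial bundle $\R^D$, and let $\phi_+$ be the fiber coordinate. Define $\phi_-$ in the same way from $\Gamma_-$ and $E^u$.

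As $V$ is tangent to $\Gamma_+$, we have $V\phi_+=-\sN_0\phi_+$. Over $\Gamma$, the quadratic form of $\sN_0$ is positive on the embedded bundle. The projection to the orthocomplement of that bundle annihilates $\phi_+$, and adding a large multiple of it to $\sN_0$ gives $\sN$.

At points of $\Gamma$ the vectors $H_{q_i}$ span the symplectic orthocomplement of $T\hat\Gamma_+$, which is $E^u$. So we can take $\psi$ to be a smooth matrix times $\phi_-$, with
\[
\sum_id\psi_i(w)H_{q_i}=Sw,\qquad w\in E^u.
\]
Then $\lambda=\operatorname{tr}S$ on $\Gamma$. Both $V|\phi_-|^2$ and $Y|\phi_-|^2$ vanish to second order on $\Gamma_-$, and at $\Gamma$ both have the quadratic part $2\la Sw,w\ra$ on $E^u$. This proves (i)--(iii) for small $O$.

The function $f_0$ is an escape function of the type used in \cite{GS,Doi94}. In the ends let $r=|x|$ and $\mu'(r)=\chi(r)(1-r^{-1/2})$, where $\chi$ increases from $0$ to $1$ on $[r_0,r_0+1]$, and let $\mu=0$ for $r\leq r_0$ and on the rest of $X$. Along geodesics $\ddot r=(|\dot x|^2-\dot r^2)/r+\cO(r^{-2})$. Hence, for large $r_0$,
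\[
V^2\mu\geq\mu'\big(\tfrac12r^{-3/2}\dot r^2+r^{-1}(|\dot x|^2-\dot r^2)-Cr^{-2}\big)\geq c\mu'r^{-3/2}.
\]
Let $\chi_O=1$ on an open neighborhood $O_1$ of $\Gamma$. Every orbit outside $\Gamma$ reaches $\{r>r_0+2\}$. So the compact set $S^*X\setminus(O_1\cup\{r>r_0+2\})$ is covered by finitely many sets $\{\zeta_j>0\}$, where $0\leq\zeta_j\in C_c^\infty(S^*X\setminus\Gamma)$ and $\varphi^{\tau_j}(\supp\zeta_j)\subset\{r>r_0+2\}$ for some $\tau_j\in\R$. Put
\[
f_1=C_1V\mu+\sum_j\int_0^{\tau_j}\zeta_j\circ\varphi^{-\tau}d\tau,\qquad Vf_1=C_1V^2\mu+\sum_j(\zeta_j-\zeta_j\circ\varphi^{-\tau_j}).
\]
Then $f_1=0$ on a neighborhood $O'\subset O_1$ of $\Gamma$. For large $C_1$ we have $Vf_1\geq0$ everywhere and $Vf_1\geq c\la x\ra^{-3/2}$ outside $O_1$. By (ii), a large multiple of $f_1$ serves as $f_0$.
\end{proof}

\begin{lemma}\label{lem:pert}
Assume \textup{(H)} and $\Theta<0$. There are $\beta_*\in C_c^\infty(S^*X)$, $c,R>0$ and an integer $m\geq1$ with the following property. If $\ep_0$ is small and $T\leq T_0(M)$, then for every admissible $L$ there are $t$-dependent $\phi_\pm,\psi,\sN,f$, with seminorms bounded in terms of $M$, for which the set $\Omega=\{|\phi_+|^2+|\phi_-|^2\leq4R\}$ is compact in $O$ and, with $V,Y,\lambda$ formed from $g(t)$:
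\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.9cm]
\item on $\Omega$ one has $V\phi_+=-\sN\phi_+$, $\sN+\sN^T\geq2\nu$, $|\psi|\leq C|\phi_-|$, $V|\phi_-|^2\geq0$ and $(V-Y)|\phi_-|^2\geq0$;
\item on $\Omega$ one has $z+V\beta_*\leq\min(\lambda,2m\nu)-2c$;
\item $f\in S^{0,0}$, $\pa_xf,\pa_tf\in S^{0,-1}$, $f=|\phi_+|^2-|\phi_-|^2$ on $\Omega$, and for each $\kappa>0$ one has $Vf\leq-c_\kappa\la x\ra^{-3/2}$ outside $\{|\phi_+|^2+|\phi_-|^2<\kappa\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first $g_*$. For large $\tau_0$, the average of $z_*-\lambda$ over any orbit segment of length $\tau_0$ in $\Gamma$ is negative. This average equals $z_*-\lambda+V\beta_*$, where on $\Gamma$
\[
\beta_*=\frac1{\tau_0}\int_0^{\tau_0}\!\!\int_0^\tau(z_*-\lambda)\circ\varphi^{\tau'}d\tau'd\tau.
\]
Replace $\psi$ by $\theta\psi$, with $\theta<1$ close to $1$. For small $R$ and $c$ and large $m$, (b) then holds with room to spare on a neighborhood of $\Omega$ in $O'$. There we also have $(V-Y)|\phi_-|^2\geq c|\phi_-|^2$, by (ii) and (iii).

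Next, extend $g(t)$ to $|t|\leq2T_0$ by Taylor polynomials at the endpoints of $[0,T]$, and take $MT_0\leq\ep_0$. On $S^1_\alpha\times S^*X$ consider the vector field $V(2T_0\sin\alpha)$, which leaves $\alpha$ fixed. It is $C^r$-close to the generator $V_*$ for $g_*$, with $r$ as large as needed if $N$ is large, and $S^1\times\Gamma$ is normally hyperbolic for $V_*$. The persistence theorem gives manifolds $\Gamma_\pm(t)$ tangent to $V(t)$. They are graphs over $\Gamma_\pm$, so there are local diffeomorphisms $\Phi_\pm(t)$, close to the identity and regular in $t$, taking $\Gamma_\pm(t)$ to $\Gamma_\pm$. Pull back $\phi_+$ by $\Phi_+$, and $\phi_-$ and $\psi$ by $\Phi_-$. Define $f$ by the formula of Lemma~\ref{lem:geom}, with the same $\chi_O$ and $f_0$.

The field $(\Phi_+)_*V(t)-V_*$ is small and tangent to $\Gamma_+$. By Taylor's formula it maps the original $\phi_+$ to a small matrix times $\phi_+$. This gives $\sN(t)$. Similarly, a $C^1$-small field tangent to $\Gamma_-$ maps $|\phi_-|^2$ to a function bounded by a small multiple of $|\phi_-|^2$. Applying this to $V$ and to $V-Y$ proves (a), and also shows that $Vf\leq-2\nu(|\phi_+|^2+|\phi_-|^2)$ on $O'$. Condition (b) is open. So is the bound for $Vf$ outside $O'$, because $(V-V_*)f=\cO(\ep_0\la x\ra^{-2})$.
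\end{proof}

\subsection{Statement and proof of the linear estimate}

It will matter that $T_0$ below does not depend on $M'$.

\begin{prop}\label{prop:lin}
Assume \textup{(H)} and $\Theta<0$. Let $L$ be admissible, with $\ep_0$ small and $T\leq T_0(M)$. For $|\sigma|\leq10m$ and $v\in C^1([0,T];H^\infty)$,
\begin{equation}\label{eq:apriori}
\|v\|_{L^\infty H^\sigma}\leq C\big(\|v(0)\|_{H^{\sigma+m}}+\|Lv\|_{L^1H^{\sigma+m}}\big).
\end{equation}
Let $\ell=3m+2$. For $v_0\in H^{\ell,2}$ and $F_0\in L^1H^{\ell,2}$, the problem $Lv=F_0$, $v(0)=v_0$ has a unique solution in $L^\infty H^{-2}$, and
\begin{equation}\label{eq:weighted}
\|v\|_{L^\infty H^{0,2}}\leq C\big(\|v_0\|_{H^{\ell,2}}+\|F_0\|_{L^1H^{\ell,2}}\big).
\end{equation}
The constants depend on $L$ and $T$ only through $M$ and $M'$.
\end{prop}

\begin{proof}
\emph{Step 1: a normal form.} We remove $\tilde B$ by the usual diagonalization, cf.\ \cite{KPV}. Suppose that $\tilde B\in\Psi^{j,-2}$, $j\leq1$, has symbol $\tilde b$, and let $S_1=\Op(\tilde b/2p)$. Since $\sC$ commutes with $P$, we have $[S_1\sC,iP]=-i(S_1P+PS_1)\sC$, which cancels $i\tilde B\sC$ to leading order. Conjugating $L$ by $1+S_1\sC$, with a finite Neumann series as parametrix, thus lowers the order of $\tilde B$ by one and changes $B$ only by an element of $\Psi^{0,-2}$.

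Do this $m+1$ times, and then conjugate by $\Op(e^{(\beta_*-\beta)/2})$, which adds $|\xi|V(\beta_*-\beta)$ to $\im b$. We obtain a real-linear $\cT$ of order $0$ with
\begin{equation}\label{eq:nf}
L'\cT=\cT L+(\text{order }{-m}),\qquad\|v\|_{H^\sigma}\leq C(\|\cT v\|_{H^\sigma}+\|v\|_{H^{\sigma-2}}).
\end{equation}
Here $L'=\pa_t+iP+iB'$, and $\im b'=|\xi|z'$ with $z'=z+V\beta_*$.

In Steps 2--4 we write $L,B$ for $L',B'$ and put
\[
\cD=\|v(0)\|_{H^{\sigma+m}}+\|Lv\|_{L^1H^{\sigma+m}}+\|v\|_{\cX^{\sigma-1/3}}.
\]
Our aim is $\|v\|_{\cX^\sigma}\leq C\cD$. Let $a\in S^{0,0}$ be real, with $\pa_xa,\pa_ta\in S^{0,-1}$, and write $A=\Op(a)$, $A^{(s)}=\Op(|\xi|^sa)$. Since $P$ is symmetric,
\[
\tfrac12\pa_t\|A^{(s)}v\|^2=\re\big\la(\pa_tA^{(s)}+i[P,A^{(s)}]-iA^{(s)}B)v+A^{(s)}Lv,\,A^{(s)}v\big\ra.
\]
The operator in parentheses lies in $\Psi^{s+1,-1}$, and $V|\xi|=0$. So, up to negligible terms,
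\begin{equation}\label{eq:energy}
\begin{split}
\tfrac12\pa_t\|A^{(s)}v\|^2={}&\re\big\la\Op\big(|\xi|^{2s+1}(V+z')a^2\big)v,v\big\ra\\
&+\re\la A^{(s)}Lv,A^{(s)}v\ra+\cO\big(\|\tilde Av\|^2_{H^{s,-1/2}}\big),
\end{split}
\end{equation}
where $\tilde A$ is any operator of order $0$ which is uniformly elliptic near $\supp a$.

\smallskip
\emph{Step 2: the incoming region.} Take $0<\kappa_0<\kappa_1<\dots<R/4$. Let $a_j=e^{-\digamma/(f-\kappa_j)}$ where $f>\kappa_j$, and $a_j=0$ elsewhere. As $f$ is bounded and $z'=\cO(\la x\ra^{-2})$, property (c) gives, for large $\digamma$,
\[
(V+z')a_j^2=\big(2\digamma(f-\kappa_j)^{-2}Vf+z'\big)a_j^2\leq-\la x\ra^{-3/2}a_j^2.
\]
Insert this into \eqref{eq:energy} with $\tilde A=A_{j-1}$, apply the G\aa rding inequality, integrate, and use \eqref{eq:interp}. For $s\leq\sigma+m$ we get
\[
\|A_jv\|_{\cX^s}\leq C\big(\cD+\|A_{j-1}v\|_{\cX^{s-1/3}}\big).
\]
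Start at $s=\sigma$ and iterate. This yields an operator $A_{\rm in}$ of order $0$, uniformly elliptic on $\{f\geq R/4\}$, with
\begin{equation}\label{eq:in}
\|A_{\rm in}v\|_{\cX^{\sigma+m}}\leq C\cD.
\end{equation}

\smallskip
\emph{Step 3: the trapped set.} Let $Q_i\in\Psi^{1,0}$ be symmetric and compactly supported in $x$, with principal symbol $q_i$ near $\Omega$. Let $v_k=Q^{\otimes k}v$ be the tensor with components $Q_{i_1}\cdots Q_{i_k}v$. By (a), $i[P,Q_i]$ has principal symbol $-2|\xi|(\sN q)_i$ on $\Omega$, while $\pa_tQ_i$ and $[B,Q_i]$ have order one. Commuting $Q_i$ with an operator of order one again gives order one. By induction, microlocally in the interior of $\Omega$,
\begin{equation}\label{eq:system}
Lv_k=-\Op(2|\xi|\sN_k)v_k+\sum_{l<k}R_{kl}v_l+Q^{\otimes k}Lv.
\end{equation}
Here the $R_{kl}$ have order one, and $\sN_k$ is the sum of the actions of $\sN$ on the $k$ factors, so that $\sN_k+\sN_k^T\geq2k\nu$.

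For $4\delta^2\leq R$, now put
\[
a_j=\chi_j(|\phi_-|^2/\delta^2)\,\chi_j(|\phi_+|^2/R).
\]
Wherever a derivative falls on the second factor, we have $f\geq R/2$. Fix $j\geq1$ and $s\leq\sigma$, and set
\[
E_k=\|A_j^{(s)}v_k\|^2,\qquad G_k=\|A_j^{(s+1/2)}v_k\|^2,\qquad0\leq k\leq m.
\]
Let $\Err$ stand for any quantity bounded by a constant, which may depend on $\delta$, times
\[
\sum_{k\leq m}\big(\|A_{j-1}v_k\|_{H^s}^2+\|Lv\|_{H^{\sigma+m}}E_k^{1/2}\big)+\|A_{\rm in}v\|^2_{H^{\sigma+m+1/2,-3/4}}+\|v\|^2_{H^{\sigma-1}}.
\]
The constants $C$ in the next four displays depend only on suprema of principal symbols, and not on $\delta$ or $j$. By \eqref{eq:energy} and \eqref{eq:system},
\begin{equation}\label{eq:Ek}
\begin{split}
\tfrac12\pa_tE_k\leq{}&\re\big\la\Op\big(|\xi|^{2s+1}(V+z'-2k\nu)a_j^2\big)v_k,v_k\big\ra\\
&+C\sum_{l<k}(G_kG_l)^{1/2}+\Err.
\end{split}
\end{equation}
By (a), $Va_j^2\leq0$ apart from a term supported in $\{f\geq R/2\}$. So for $k=m$, (b) shows that the first term on the right is at most $-2cG_m+\Err$.

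For $k<m$ we use the bracket. Let $\Psi_i$ be symmetric with principal symbol $|\xi|^{2s+1}\psi_ia_j^2$. Then
\[
\sum_i\la i[Q_i,\Psi_i]v_k,v_k\ra=2\sum_i\im\la Q_iv_k,\Psi_iv_k\ra.
\]
The $Q_iv_k$ are the components of $v_{k+1}$, and $|\psi|\leq C\delta$ on $\supp a_j$. Hence the right hand side is bounded by $C\delta(G_kG_{k+1})^{1/2}+\Err$. By \eqref{eq:Y}, the operator on the left has principal symbol $|\xi|^{2s+1}(Y+\lambda+\cO(\delta))a_j^2$, where the $\cO(\delta)$ term comes from $Y|\xi|$. Therefore
\begin{equation}\label{eq:bracket}
\big|\big\la\Op\big(|\xi|^{2s+1}(Y+\lambda)a_j^2\big)v_k,v_k\big\ra\big|\leq C\delta\big(G_k+(G_kG_{k+1})^{1/2}\big)+\Err.
\end{equation}
Now split $V+z'=(Y+\lambda)+(V-Y)+(z'-\lambda)$. By (a), $(V-Y)a_j^2\leq0$ apart from a term supported in $\{f\geq R/2\}$. By (b), $z'-\lambda\leq-2c$. Thus for all $k\leq m$, with the convention $G_{m+1}=0$,
\[
\tfrac12\pa_tE_k\leq-(2c-C\delta)G_k+C\delta(G_kG_{k+1})^{1/2}+C\sum_{l<k}(G_kG_l)^{1/2}+\Err.
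\]

Multiply by $\delta^k$ and sum over $k$. Each cross term is at most $C\delta^{1/2}\sum_k\delta^kG_k$. We may therefore fix $\delta$ so small that
\begin{equation}\label{eq:lyap}
\tfrac12\pa_t\sum_k\delta^kE_k\leq-c\sum_k\delta^kG_k+\Err.
\end{equation}
Integrating, and using \eqref{eq:interp} and \eqref{eq:in}, we find
\[
\sum_k\|A_jv_k\|_{\cX^s}\leq C\Big(\cD+\sum_k\|A_{j-1}v_k\|_{\cX^{s-1/3}}\Big).
\]
For $s=\sigma-m$ the right hand side is at most $C\cD$. Iterating up to $s=\sigma$ gives
\begin{equation}\label{eq:trap}
\|A_Jv\|_{\cX^\sigma}\leq C\cD
\end{equation}
for some $J$. Note that $a_J=1$ where $|\phi_+|^2+|\phi_-|^2\leq\delta^2$.

\smallskip
\emph{Step 4: the remaining region.} Take $a=e^{\digamma f}$, which is elliptic. By (c), for large $\digamma$,
\[
(V+z')a^2\leq-\la x\ra^{-3/2}a^2+Ca_J^2.
\]
So \eqref{eq:energy} and \eqref{eq:trap} give $\|v\|_{\cX^\sigma}\leq C\cD$. By interpolation, the term $\|v\|_{\cX^{\sigma-1/3}}$ in $\cD$ can be replaced by $\|v\|_{L^\infty H^{\sigma-2}}$.

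We return to the original $L$ by \eqref{eq:nf}, working on $[0,t]$. The equation gives $\|\pa_tv\|_{H^{\sigma-2}}\leq C\|v\|_{H^\sigma}+\|Lv\|_{H^{\sigma-2}}$, and hence
\[
\|v(t)\|_{H^\sigma}\leq C\Big(\|v(0)\|_{H^{\sigma+m}}+\|Lv\|_{L^1H^{\sigma+m}}+\int_0^t\|v\|_{H^\sigma}dt'\Big).
\]
Gr\"onwall's inequality proves \eqref{eq:apriori}.

\smallskip
\emph{Step 5: existence, uniqueness and weights.} Uniqueness in $L^\infty H^{-2}$ follows by approximation from \eqref{eq:apriori} with $\sigma=-m-4$.

Let $L^\dagger$ be the adjoint of $L$ with respect to $\re\la\cdot,\cdot\ra$. Reversing time and conjugating by $\sC$ turns $L^\dagger$ into an operator of the same form, with $b(x,-\xi)$ in place of $b(x,\xi)$. This operator is admissible relative to $-z_*$. Reversal of geodesics changes the sign of $\int z_*$, and it preserves $J^u_\tau$ up to bounded factors because $E^u$ and $E^s$ are symplectically dual. So $-z_*$ has the same $\Theta$, and we choose $m$, $\ep_0$ and $T_0$ to serve both signs. Then \eqref{eq:apriori} holds for $L^\dagger$, backwards in time. Applying it at order $-\sigma-m$, with $0\leq\sigma\leq\ell$, the Hahn--Banach theorem produces a solution in $L^\infty H^\sigma$ obeying \eqref{eq:apriori} whenever the right hand side is finite.

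Finally let $\omega=\la x\ra/(1+\ep\la x\ra)$. Uniformly in $\ep\in(0,1)$, the commutator $[L,\omega]$ maps $H^s\to H^{s-1}$, and $[L,\omega^2]$ maps $H^{s,1}\to H^{s-1}$. Apply what we have proved to $v$, $\omega v$ and $\omega^2v$ in turn, letting $\ep\to0$. This bounds $v$ in $L^\infty$ with values in $H^{2m+2,0}$, $H^{m+1,1}$ and $H^{0,2}$, which proves \eqref{eq:weighted}.
\end{proof}

\section{Well-posedness in the quasilinear setting}\label{sec:nl}

\subsection{The differentiated equation}

The loss in \eqref{eq:weighted} is affordable because, once all terms of high order have been put into the linear operator, the remainder is much smoother than the solution. This is the principle behind Bony's paralinearization \cite{Bo}; here the Leibniz rule suffices.

Write \eqref{eq:main} as
\[
\pa_tu=\cN(u)=i\Delta_eu+\cN_1(x,U),\qquad U=(u,\nabla u,\nabla^2u),
\]
and let $\cN'(u)$ be the linearization. We have $\cN_1(x,0)=0$ and $\pa_U\cN_1(x,0)=\cO(\la x\ra^{-2})$. The operator $\Lambda=1-\Delta_e$ is an isomorphism $H^{s+2,r}\to H^{s,r}$, with inverse in $\Psi^{-2,0}$.

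Let $s$ be even and large compared with $n,\ell,N$. Then $\Lambda^{s/2}\cN_1(x,U)$ is a finite sum of real-multilinear expressions
\[
c(x,U)[\nabla^{j_1}U,\dots,\nabla^{j_l}U],\qquad j_1\geq\dots\geq j_l\geq1,\quad j_1+\dots+j_l\leq s.
\]
Let $\cR_s(u)$ be the sum of the terms with $l=0$ or $j_1\leq s-\ell-4$. The terms with $l=0$ vanish at $U=0$. In the others, after $\ell$ further differentiations one factor has at most $s-2$ derivatives of $u$, and the rest are bounded by Sobolev embedding. Thus
\begin{equation}\label{eq:rem}
\cR_s\ \text{maps bounded sets of }H^{s-2,2}\text{ to bounded sets of }H^{\ell,2}.
\end{equation}
In each remaining term, $j_2+\dots+j_l\leq\ell+3$. There we express the first factor through $u=\Lambda^{-s/2}w$, and regard everything else as a coefficient. This gives
\begin{equation}\label{eq:para}
\Lambda^{s/2}(\pa_tu-\cN(u))=L_{s,u}w-\cR_s(u),\qquad w=\Lambda^{s/2}u,
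\end{equation}
where the coefficients of $L_{s,u}$ involve at most $\ell+5$ derivatives of $u$, for every $s$. All coefficients coming from $\cN_1$ are $\cO(\la x\ra^{-2})$. By continuity, \eqref{eq:para} holds for $u$ with values in $H^{s-2,2}$.

The terms of $\Lambda^{s/2}\cN(u)$ in which one factor carries $s+1$ or $s+2$ derivatives of $u$ coincide with the terms of these orders in $\Lambda^{s/2}\cN'(u)v$ at $v=u$. Hence $L_{s,u}$ agrees to the two leading orders with $\pa_t-\Lambda^{s/2}\cN'(u)\Lambda^{-s/2}$. It therefore has the form considered in Section~\ref{sec:lin}, with $g=g(x,u,du)$, with $z$ computed from $\cN'(u)$ as in the introduction, and with
\[
\beta=2s\log(|\xi|_e/|\xi|_g).
\]
In particular, neither $g$ nor $z$ depends on $s$.

\subsection{Proof of Theorem~\ref{thm:wp}}

The function $\bar u(-t)$ solves an equation of the same type with the same $g_*$ and $Z$, so we consider $t\geq0$ only. Fix a large even $s=s_0$, and use $\|\Lambda^{s/2}\cdot\|_{H^{0,2}}$ as the norm on $H^{s,2}$. Choose $\ep_1\leq1$ so small that the two $\ep_0$-conditions in the definition of admissibility hold on an $H^{s-1,2}$-neighborhood of the closed $\ep_1$-ball about $u_*$ in $H^{s,2}$. Let $\cK$ be the set of functions $u$ on $[0,T]\times X$ with
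\[
\|u-u_*\|_{L^\infty H^{s,2}}\leq\ep_1,\qquad\|\pa_t^ju\|_{L^\infty H^{s-2j,2}}\leq M_j,\quad1\leq j\leq N.
\]
The constants $M_j$ are chosen below, independently of $T$. The set $\cK$ is convex, and it is compact in $C([0,T];H^{s-1,1})$ by the theorems of Rellich and Arzel\`a--Ascoli.

For $u\in\cK$ the operator $L_{s,u}$ is admissible, with $M,M'$ depending on the $M_j$. Let $w_0=\Lambda^{s/2}u_0\in H^{\ell+2,2}$. For small $T$, Proposition~\ref{prop:lin} solves
\begin{equation}\label{eq:iter}
L_{s,u}\tilde w=\cR_s(u),\qquad\tilde w(0)=w_0,
\end{equation}
and we put $\tilde u=\Lambda^{-s/2}\tilde w$. The difference $\tilde w-w_0$ has zero data, and its forcing $\cR_s(u)-L_{s,u}w_0$ is bounded in $L^\infty H^{\ell,2}$. So \eqref{eq:weighted} gives
\[
\|\tilde u-u_0\|_{L^\infty H^{s,2}}\leq C(M_1,\dots,M_N)\,T.
\]

Suppose for the moment that $\|\tilde u-u_*\|_{L^\infty H^{s,2}}\leq\ep_1$. Differentiating \eqref{eq:iter} $j-1$ times in $t$ then bounds $\pa_t^j\tilde u$ in $L^\infty H^{s-2j,2}$, inductively, in terms of $M_1,\dots,M_{j-1}$ alone. We define $M_j$ to be this bound. Only now do we choose $\ep$ and $T$ so small that the supposition holds. Then $u\mapsto\tilde u$ maps $\cK$ to itself.

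This map is continuous. Indeed, if $u_k\to u$ in $\cK$, then every limit point of the $\tilde u_k$ yields a solution of \eqref{eq:iter}, and that solution is unique. By Schauder's theorem there is a fixed point $u$, and by \eqref{eq:para} it solves \eqref{eq:main}.

The difference $v$ of two solutions $u,u'\in\cK$ satisfies
\[
\pa_tv=\Big(\int_0^1\cN'(u'+\theta(u-u'))\,d\theta\Big)v.
\]
This is an admissible equation, so \eqref{eq:lip} follows from \eqref{eq:weighted}, after decreasing $T$. Any other solution in $L^\infty H^{s,2}$ is continuous in $H^{s-1,2}$, and the equation bounds its time derivatives. The same argument thus applies for a short time after any instant at which it agrees with $u$. This proves uniqueness.

For higher regularity, suppose that $u\in L^\infty H^{s'-2,2}$ for an even $s'>s$, and that $u_0\in H^{s'+\ell,2}$. Then $w=\Lambda^{s'/2}u\in L^\infty H^{-2}$ solves $L_{s',u}w=\cR_{s'}(u)$, and the right hand side lies in $L^\infty H^{\ell,2}$ by \eqref{eq:rem}. The operator $L_{s',u}$ is admissible with the same $\ep_0$ and $M$ as $L_{s,u}$; only $M'$ has changed. So Proposition~\ref{prop:lin} applies on the same interval, and it bounds $w$ in $L^\infty H^{0,2}$. Induction on $s'$ finishes the proof.\qed

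\section{Ill-posedness above the threshold}\label{sec:ip}

We now follow a single wave for an arbitrarily large multiple of the Ehrenfest time. This is possible because the flow on $\Gamma$ grows subexponentially, and because the identity behind \eqref{eq:bracket} is two-sided.

\subsection{Notation and definitions}

\begin{itemize}[leftmargin=0.8cm]
\item Let $h\to0$ and $\delta=h^{1/10}$. The class $S_\delta$ consists of the symbols supported in $\{C^{-1}\leq|\xi|\leq C\}$ with $|\pa^\alpha a|\leq C_\alpha\delta^{-|\alpha|}$, and $\Op_h$ is a semiclassical quantization. Successive terms in the expansions for products, adjoints and conjugation by Fourier integral operators gain $h\delta^{-2}$, and so does the error in the sharp G\aa rding inequality. See \cite[Chapters~4, 11, 14]{Zw} and \cite[\S3]{DG}.

\item A family $v$ is \emph{negligible} on a set if $\|\Op_h(a)v\|=\cO(h^\infty)$, uniformly in time, for every $a\in S_\delta$ supported there.

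\item The objects $\phi_\pm,\psi,\sN,Y,\lambda,f$ are those of Lemma~\ref{lem:geom}, for the fixed metric $g_*$. Thus $Vf\leq0$ everywhere. We take $R$ so small that $\{|\phi_+|^2+|\phi_-|^2\leq4R\}$ is compact in $O'$, and $m$ so large that $2m\nu\geq\max_\Gamma\lambda$. We write $\sH=|\xi|V$.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:ip}}

\emph{Step 1: reduction.} Let $Lv=0$ be the linearization along $u$. For each $j$, consider the data $v_0\in H^{\infty,2}$ which admit a solution of norm at most $j$ in $L^\infty([0,T/j];H^{-j})$. They form a closed, convex, symmetric set. If the union of these sets is not meagre, then one of them is a neighborhood of $0$. In that case, for some $j_0$, every $v_0$ admits a solution with
\begin{equation}\label{eq:contra}
\|v\|_{L^\infty([0,T/j_0];H^{-j_0})}\leq C\|v_0\|_{H^{j_0,2}}.
\end{equation}
The conclusion of Theorem~\ref{thm:wp} implies the same: it provides a smooth solution $u$, and by \eqref{eq:lip} the difference quotients of solutions have weak limits which solve $Lv=0$. It thus suffices to contradict \eqref{eq:contra}.

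The coefficients are now smooth. So the normal form in the proof of Proposition~\ref{prop:lin} removes $\tilde B$ to infinite order, without changing the principal symbol of $B$. We work with the transformed solution, still called $v$. Its initial value can be prescribed up to a smoothing operator.

A weak limit of averages over maximizing orbit segments is an invariant measure on $\Gamma$ for which $z_*-\lambda$ has mean $\Theta$. By Birkhoff's theorem there is an orbit $\rho_\tau=\varphi^\tau\rho_0$ in $\Gamma\subset\{|\xi|=1\}$ with
\[
I(\tau):=\int_0^\tau(z_*-\lambda)(\rho_{\tau'})\,d\tau'\geq\Theta\tau/2\qquad\text{for large }\tau.
\]
Choose $K$ with $K\Theta/4>4j_0+n$, and put
\[
\ep=\min\Big(\frac\Theta4,\frac1{50K}\Big),\qquad\tau_h=K\log(1/h),\qquad r_\tau=\delta^{1/2}e^{2\ep\tau}.
\]
Then $r_\tau\leq h^{1/100}$ for $\tau\leq\tau_h$.

We use the time $\tau=2t/h\in[0,\tau_h]$. On this interval the coefficients differ from their initial values by $\cO(h\log(1/h))$, and $P(t)$ is symmetric. Hence for real $a\in S_\delta$ with $\pa_\tau a\in\delta^{-1}S_\delta$, and $\tilde a=1$ on $\supp a$,
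\begin{equation}\label{eq:senergy}
\begin{split}
\pa_\tau\|\Op_h(a)v\|^2={}&\re\big\la\Op_h\big((\pa_\tau+\sH+|\xi|z_*)a^2\big)v,v\big\ra\\
&+\cO(h^{2/3})\|\Op_h(\tilde a)v\|^2+\cO(h^\infty),
\end{split}
\end{equation}
provided that $v$ is polynomially bounded in $h^{-1}$.

As in Section~\ref{sec:lin}, let $Q_i$ be a symmetric quantization of $h^{-1}q_i$, cut off to a compact neighborhood of $\Gamma$, and let $v_k=Q^{\otimes k}v$. Microlocally near $\Gamma$, the $v_k$ solve the analogue of \eqref{eq:system}. In the time $\tau$ its damping term is $-\Op_h(|\xi|\sN_k)v_k$, and $R_{kl}=\cO(\log(1/h))$. The logarithm comes from commuting $Q_i$ with $P(t)-P(0)$.

\smallskip
\emph{Step 2: the data.} The cone $\hat\Gamma_+$ is coisotropic. Indeed, by the Jacobi identity, on $\hat\Gamma_+$ the matrix $\Pi=(\{q_i,q_k\})$ satisfies $V\Pi=-\sN\Pi-\Pi\sN^T$. It is bounded along backward orbits, so it vanishes. By \cite[Theorem~21.2.4]{Ho} there are symplectic coordinates $(y,y',\eta,\eta')$ centered at $\rho_0$ in which $\hat\Gamma_+=\{\eta=0\}$. Here $y\in\R^{n_u}$ with $n_u=\dim E^u$, and the $\pa_y$ span $E^u$ at $\rho_0$.

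Let $\mathcal U$ be a microlocally unitary Fourier integral operator quantizing these coordinates. Take
\[
v(0)=\mathcal U\big[\chi(y/\delta^{1/2},y'/\delta^{1/2})\big]+\cO(h^\infty),
\]
where $\chi\in C_c^\infty(\R^n)$ equals $1$ near $0$ and has small support. Let $v$ be the solution given by \eqref{eq:contra}. Then
\begin{equation}\label{eq:poly}
\|\Op_h(a)v\|\leq Ch^{-2j_0},\qquad a\in S_\delta.
\end{equation}

\smallskip
\emph{Step 3: localization.} Suppose that $b_j\in S_\delta$, $j\geq0$, are cutoffs with $b_{j-1}=1$ on $\supp b_j$, and that $v(0)$ is negligible on $\supp b_0$. Suppose also that $(\pa_\tau+\sH)b_j^2\leq0$, up to terms supported where $v$ is already known to be negligible. By \eqref{eq:senergy}, the quantities $e_j=\|\Op_h(b_j)v\|^2$ satisfy
\[
\pa_\tau e_j\leq C_0e_j+h^{1/2}e_{j-1}+\cO(h^\infty)
\]
for small $h$, with $C_0$ independent of $j$. Starting from \eqref{eq:poly}, we obtain
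\[
e_j\leq C_je^{C_0\tau}(\tau_hh^{1/2})^jh^{-4j_0}.
\]
So $v$ is negligible on the set where all $b_j$ equal $1$. We apply this twice.

First take $b_j=\chi_j(3-4f/R)\,\chi_j(\frac12\log^2|\xi|)$. This shows that $v$ is negligible on $\{f\geq R/2,\ \log^2|\xi|\leq2\}$.

For the second application, choose a Riemannian metric on $T^*X$ near $\Gamma$ in which $T\hat\Gamma$, $E^u$ and $E^s$ are orthogonal. We require the linearized $\sH$-flow to contract $E^s$, and to increase squared lengths in $T\hat\Gamma$ at a rate of at most $2\ep$. By (H), such a metric on $T\hat\Gamma$ is obtained by averaging with the weight $e^{-2\ep\tau}$ over a long interval. Let $d$ be the distance to $\rho_\tau$. The $E^u$-component of $\exp_{\rho_\tau}^{-1}(\rho)$ is $\cO(|\phi_-|+d^2)$. Hence, for small $d$,
\[
(\pa_\tau+\sH)d^2\leq2\ep d^2+C|\phi_-|^2+Cd^3.
\]
Since $\pa_\tau r_\tau^2=4\ep r_\tau^2$, the quotient $r_\tau^2/d^2$ increases along the flow in the region where $d\asymp r_\tau$ and $|\phi_-|\leq2\delta$. We can therefore take
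\[
b_j=\chi_j\big(|\phi_-|^2/2\delta^2\big)\,\chi_j(|\phi_+|^2/R)\,\chi_j(r_\tau^2/d^2)\,\chi_j(\log^2|\xi|).
\]
Derivatives of the second factor are supported in $\{f\geq R/2\}$. The data are negligible on $\supp b_0$ if $\supp\chi$ is small enough. It follows that
\begin{equation}\label{eq:loc}
v\ \text{is negligible on }\{|\phi_-|^2\leq2\delta^2,\ r_\tau\leq d\leq2r_\tau\}.
\end{equation}

\smallskip
\emph{Step 4: growth.} Put
\[
a_j=\chi_j(|\phi_-|^2/\delta^2)\,\chi_j(d^2/r_\tau^2),\qquad E_{j,k}=\|\Op_h(a_j)v_k\|^2,\qquad\cE_j=\sum_{k\leq m}\delta^kE_{j,k}.
\]
We first estimate these at $\tau=0$. Microlocally, $\mathcal U^{-1}Q_i\mathcal U$ is a linear combination of $1$ and the $D_y$, with bounded semiclassical operators as coefficients. Each $D_y$ applied to the data costs $\delta^{-1/2}$. Also, $\phi_-$ has rank $n_u$ on $\{\eta=\eta'=0\}$. So the part of this Lagrangian which lies in $\supp a_j$ has volume comparable to $\mathsf m=\delta^{(n+n_u)/2}$, and the same is true of the part on which $a_j=1$ and the amplitude equals $1$. Expanding the action of $\Op_h(a_j)$ to high order gives
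\begin{equation}\label{eq:init}
\cE_j(0)\leq C_j\mathsf m,\qquad E_{j,0}(0)\geq c_j\mathsf m.
\end{equation}

By \eqref{eq:loc}, all terms in which the second factor of $a_j$ is differentiated are $\cO(h^\infty)$. Modulo these, Lemma~\ref{lem:geom} shows that for fixed $\theta$ and small $h$,
\[
(\sH-\theta Y)a_j^2\leq0\ \text{ if }0\leq\theta<1,\qquad(\sH-\theta Y)a_j^2\geq0\ \text{ if }\theta>1.
\]
On $\supp a_j$, the functions $|\xi|z_*$ and $\lambda$ differ by $o(1)$ from their values at $\rho_\tau$. The identity used for \eqref{eq:bracket}, now with $\Psi_i$ quantizing $\psi_ia_j^2$, gives for $k<m$
\[
\big|\big\la\Op_h\big((Y+\lambda)a_j^2\big)v_k,v_k\big\ra\big|\leq C\delta(E_{j,k}E_{j,k+1})^{1/2}+Ch^{2/3}\sum_{l\leq k+1}E_{j-1,l}+\cO(h^\infty).
\]

Insert this into \eqref{eq:senergy} for $v_k$, writing $\sH=(\sH-\theta Y)+\theta(Y+\lambda)-\theta\lambda$. For $k<m$ take $\theta$ slightly below $1$ and discard the damping term. For $k=m$ take $\theta=0$ and use $2m\nu\geq\lambda$. After summation with the weights $\delta^k$, the cross terms are $\cO(\delta^{1/2}\log(1/h))\cE_j$. Thus, for small $h$,
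\[
\pa_\tau\cE_j\leq(I'(\tau)+\ep)\cE_j+h^{1/2}\cE_{j-1}+\cO(h^\infty).
\]
Both $\cE_0$ and $e^{\pm I}$ are bounded by fixed powers of $h^{-1}$. By iteration and \eqref{eq:init}, for all large $j$,
\begin{equation}\label{eq:upper}
\cE_j(\tau)\leq C_j\mathsf m\,e^{I(\tau)+\ep\tau}.
\end{equation}

For $k=0$ there is neither a damping term nor an $R_{kl}$. So we may instead take $\theta$ slightly above $1$, and get the reverse inequality
\[
\pa_\tau E_{j,0}\geq(I'(\tau)-\ep)E_{j,0}-C\delta^{1/2}(\cE_j+\cE_{j-1})-\cO(h^\infty).
\]
Fix a large $j$. By \eqref{eq:init} and \eqref{eq:upper},
\[
e^{-I(\tau_h)+\ep\tau_h}E_{j,0}(\tau_h)\geq\big(c_j-C\delta^{1/2}\tau_he^{2\ep\tau_h}\big)\mathsf m.
\]
The subtracted term is $\cO(h^{1/100}\log(1/h))$, and $\mathsf m\geq h^n$. Therefore
\[
E_{j,0}(\tau_h)\geq c\,h^{\,n-K\Theta/4}.
\]
By the choice of $K$, this contradicts \eqref{eq:poly} for small $h$.\qed

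\begin{rmk}
The subexponential bound in (H) is used in full only in this section. Theorem~\ref{thm:wp} needs $r$-normal hyperbolicity for a single large $r$, and it already covers all initial metrics $g(x,u_0,du_0)$ with $u_0$ near $u_*$.
\end{rmk}

\end{document}
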